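\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\allowdisplaybreaks

\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\begin{document}

\title{Product decompositions in arbitrary finite groups and a Jordan
type theorem for eigenvectors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We show that the Bogolyubov--Sanders theorem holds in every finite group.
If $A$ has density $\alpha$ in $G$, then $AA^{-1}AA^{-1}$ contains a large
Bohr set of a subgroup $H$ of index at most $\exp(c\log^6(3/\alpha))$, and
in particular it contains $[H,H]$. No bound polynomial in $1/\alpha$ is
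possible.

The same method extends the ``Gowers trick'' to groups which are not
quasirandom: three dense sets have product $G$ unless one of them is
concentrated on a translate of a large Bohr set.

Both results rest on a variant of Jordan's theorem. Every finite subgroup of
$GL(d,\mathbb C)$ has a subgroup of index at most $d^{\,c\log d}$ whose
elements have a common eigenvector.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The \emph{density} of a subset $A$ of a finite group $G$ is $|A|/|G|$. How
much of $G$ is covered by a product of a few dense sets? For groups without
small representations there is a very satisfactory answer, which Nikolov and
Pyber \cite{NP} extracted from the work of Gowers \cite{Gow} on product-free
sets.

\setcounter{thm}{-1}
\begin{prop}
\label{prop:0}
Suppose that every non-trivial representation of $G$ has degree at least $k$.
If the product of the densities of $A,B,C\subseteq G$ exceeds $1/k$, then
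$ABC=G$. \hfill $\square$
\end{prop}

Nikolov and Pyber asked for analogues of this statement for smaller sets.
They also explained why something must then change. By their Jordan type
theorem a group with an irreducible representation of degree $k\geq2$ has a
proper subgroup of index $O(k^2)$, and products of subsets of this subgroup
never leave it. A second obstruction is given by intervals in cyclic groups.

Our purpose is to show that in every finite group these two obstructions
account for everything, with quasipolynomial bounds. They are combined in the
following notion. Let $H$ be a subgroup of $G$, let $\chi_1,\dots,\chi_r$ be
linear characters of $H$ and let $0<\theta\leq1$. We call
\[
\B=\{h\in H:\ |\chi_i(h)-1|\leq\theta \text{ for } 1\leq i\leq r\}
\]
a \emph{Bohr set} of \emph{index} $|G:H|$, \emph{rank} $r$ and \emph{radius}
$\theta$. It contains the commutator subgroup $H'$. Its \emph{complexity} is
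$m=\log|G:H|+r\log(8/\theta)$. Dividing the unit circle into at most
$8/\theta$ arcs of length at most $\theta$, we see by the pigeonhole principle
that $\B$ has density at least $e^{-m}$ in $G$.

Throughout the paper $0<\alpha\leq1$ and
\[
L=\log(3/\alpha).
\]
The letter $c$ stands for a positive absolute constant, not always the same.

\begin{thm}
\label{thm:1}
Let $G$ be a finite group and let $A\subseteq G$ have density at least
$\alpha$. Then $AA^{-1}AA^{-1}$ contains a Bohr set of index at most
$\exp(cL^6)$, rank at most $cL^4$ and radius at least $e^{-cL}$.

In particular $AA^{-1}AA^{-1}\supseteq H'$ for some subgroup $H$ of index at
most $\exp(cL^6)$. \hfill $\square$
\end{thm}

For abelian groups this is the quasipolynomial form of Bogolyubov's lemma due
to Sanders \cite{Sa}. For arbitrary finite groups a qualitative version, with
$H$ normal, was proved by Conant \cite{Co}. Combining Bogolyubov's original
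argument with Jordan's theorem gives an index which is exponential in a power
of $1/\alpha$, and we know of no better earlier bound valid in all groups.

Strong bounds have been available for particular families. Evra, Kindler and
Lifshitz \cite{EKL} proved that in $SL(n,q)$ the set $AA^{-1}AA^{-1}$ contains
a subgroup of density $\alpha^c$, and Keevash and Lifshitz \cite{KL} obtained
a result of the same kind in alternating groups for sets that are not too
sparse. These theorems depend on hypercontractive inequalities for the groups
in question, and for those groups they are sharper than Theorem~\ref{thm:1}.
In general, however, a polynomial bound is false: the index may have to be as
large as $\exp(cL\log L)$, see Proposition~\ref{prop:4.1}. So
Theorem~\ref{thm:1} is best possible up to the exponent of $L$.

Next we have an analogue of Proposition~\ref{prop:0} in which nothing is
assumed about the group.

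\begin{thm}
\label{thm:2}
For $0<\varepsilon<1$ there is a constant $c(\varepsilon)$ with the following
property. Let $A,B,C$ be subsets of a finite group $G$, each of density at
least $\alpha$. Suppose that for every Bohr set $\B$ of complexity at most
$c(\varepsilon)L^{12}$ and all $x,y\in G$ we have
\[
\frac{|A\cap x\B y|}{|\B|}<\Bigl(1+\frac{\varepsilon}{25}\Bigr)\frac{|A|}{|G|},
\]
and that the same holds for $B$. Then for every $g\in G$ the number of triples
in $A\times B\times C$ with product $g$ is within a factor $1\pm\varepsilon$
of $|A||B||C|/|G|$. In particular $ABC=G$. \hfill $\square$
\end{thm}

For abelian groups this is essentially the main step in the work of Kelley and
Meka \cite{KM} on progression-free sets. Results of this type for alternating
and special linear groups are in \cite{KL,EKL}.

If $A$ is product-free, then $1\notin AAA^{-1}$. So by Theorem~\ref{thm:2} a
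product-free set of density $\alpha$, in any finite group, has density at
least $1.02\alpha$ in a translate of a Bohr set of complexity at most
$cL^{12}$. In groups of small exponent Bohr sets can be replaced by subgroups.

\begin{cor}
\label{cor:3}
Let $G$ be a finite group of exponent $n$ and let $A,B,C\subseteq G$ have
density at least $\alpha$. Then $AA^{-1}AA^{-1}$ contains a subgroup of index
at most $n^{cL^6}$, and $ABC$ contains a coset of a subgroup of index at most
$n^{cL^{13}}$. \hfill $\square$
\end{cor}

The group theory behind these results is contained in the following theorem.

\begin{thm}
\label{thm:4}
There is an absolute constant $c_0$ such that every finite subgroup of
$GL(d,\mathbb C)$ has a subgroup of index at most $\exp(c_0\log^2d)$ whose
elements have a common eigenvector. \hfill $\square$
\end{thm}

Jordan's theorem gives a subgroup with a whole basis of common eigenvectors,
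but its index can be as large as $(d+1)!$. Nikolov and Pyber found a
permutation representation of degree $O(d^2)$ with abelian kernel. What we
need is different: by Frobenius reciprocity, Theorem~\ref{thm:4} places every
irreducible representation inside a \emph{monomial} representation which is
not much larger. The proof follows their analysis of primitive groups. It uses
the classification of finite simple groups (CFSG), which is needed nowhere
else in the paper.

The link between Theorem~\ref{thm:4} and product sets is
Proposition~\ref{prop:1.2}, a version of Chang's lemma \cite{Ch} for arbitrary
finite groups. A large Fourier coefficient at a monomial representation can be
detected on a single basis vector, and passing to the stabiliser of the
corresponding line lowers a certain entropy by a fixed amount. Entropy proofs
of the abelian lemma appear in \cite{IMR,Le}.

The remaining analytic ideas are borrowed. Almost-periods come from Croot and
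Sisask \cite{CS}, and we combine them with Chang's lemma as Sanders does
\cite{Sa}. Section~\ref{sec:2} follows Kelley and Meka \cite{KM}, as presented
in \cite{BS} and in the matrix form of \cite{KLM}. We include proofs of all
these steps.

\section{Bogolyubov type theorems}
\label{sec:1}

\renewcommand{\thethm}{\thesection.\arabic{thm}}
\setcounter{thm}{0}

In this section we deduce Theorem~\ref{thm:1} from Theorem~\ref{thm:4}.

All representations are unitary and $\|\cdot\|$ is the operator norm. For a
real measure $\lambda$ on a finite group $H$ put
$\|\lambda\|_1=\sum_h|\lambda(h)|$, $\check\lambda(h)=\lambda(h^{-1})$ and
$\rho(\lambda)=\sum_h\lambda(h)\rho(h)$. Convolution of measures satisfies
$\rho(\lambda*\lambda')=\rho(\lambda)\rho(\lambda')$. The uniform probability
measure on a set $K$ is denoted by $u_K$.

For probability measures we write $\Ent\mu=-\sum\mu\log\mu$ and
$D(\mu\,\|\,\nu)=\sum\mu\log(\mu/\nu)$. Pinsker's inequality states that
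$D(\mu\,\|\,\nu)\geq\frac12\|\mu-\nu\|_1^2$.

\begin{lem}
\label{lem:1.1}
Let $\mu$ be a probability measure on $H$, and let $\rho$ be an irreducible
representation of $H$ of degree $d\geq2$ with $\|\rho(\mu)\|\geq\frac12$. Then
$H$ has a subgroup $K$ of index at most $\exp(c_0\log^2d)$ such that
\[
\Ent(\mu*u_{K'})\leq\Ent(\mu*u_{H'})-\tfrac1{128}.
\]
\end{lem}

\begin{proof}
By Theorem~\ref{thm:4} the restriction of $\rho$ to some subgroup $K_0$ of
index at most $\exp(c_0\log^2d)$ contains a linear character. Hence $\rho$ is
a constituent of the representation $\pi$ induced from this character. We
regard the $\pi(h)$ as unitary monomial matrices. For any measure $\lambda$,
the absolute values in each row and each column of $\pi(\lambda)$ then have
sum at most $\|\lambda\|_1$.

Put $T=\pi(\mu-\mu*u_{H'})$. As $\rho$ is irreducible and not linear, $H'$
fixes no non-zero vector in it, so $\rho(u_{H'})=0$. Therefore
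$\|T\|\geq\|\rho(\mu)\|\geq\frac12$. By the Schur test $\|T\|^2$ is at most
the largest absolute row sum of $T$ times its largest absolute column sum.
The row sums are at most $2$. So there is a basis vector $v$ for which $Tv$
has $\ell^1$-norm at least $\frac18$.

Let $K$ be the stabiliser of the line through $v$. It is conjugate to $K_0$,
and $K'$ fixes $v$. Thus $Tv=\pi(\mu*u_{K'}-\mu*u_{H'})v$, and it follows that
\[
\|\mu*u_{K'}-\mu*u_{H'}\|_1\geq\tfrac18 .
\]
Since $K'\leq H'$, these two measures give the same mass to each coset of
$H'$, and the second is constant on each coset. Hence
\[
\Ent(\mu*u_{H'})-\Ent(\mu*u_{K'})=D(\mu*u_{K'}\,\|\,\mu*u_{H'})\geq\tfrac1{128}
\]
by Pinsker's inequality.
\end{proof}

\begin{prop}
\label{prop:1.2}
Let $S\subseteq G$ have density at least $e^{-\Lambda}$ and let $d_0\geq2$.
Then there are a subgroup $H$, a probability measure $\mu$ on $H$ supported in
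a left translate of $S$, and linear characters $\chi_1,\dots,\chi_r$ of $H$
such that
\begin{itemize}
\item[\rm (i)] $|G:H|\leq\exp(256c_0\Lambda\log^2d_0)$ and $r\leq32\Lambda$;
\item[\rm (ii)] every irreducible representation $\rho$ of $H$ of degree at
most $d_0$ with $\|\rho(\mu)\|\geq\frac12$ is a linear character of the form
$\prod\chi_i^{e_i}$ with $e_i\in\{-1,0,1\}$.
\end{itemize}
\end{prop}

\begin{proof}
For a subgroup $H$ and a probability measure $\mu$ on it put
\[
\Delta_1(H,\mu)=\log|H|-\Ent\mu,\qquad
\Delta_2(H,\mu)=\Ent(\mu*u_{H'})-\Ent\mu .
\]
Then $0\leq\Delta_2\leq\Delta_1$. We start with the pair $(G,u_S)$, for which
$\Delta_1+\Delta_2\leq2\Lambda$.

Suppose that for the current pair $(H,\mu)$ there is an irreducible $\rho$ of
degree between $2$ and $d_0$ with $\|\rho(\mu)\|\geq\frac12$. Take $K$ as in
Lemma~\ref{lem:1.1}. Let $g_iK$ be the cosets of positive measure $p_i$, and
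define probability measures on $K$ by $\mu_i(x)=\mu(g_ix)/p_i$. The number
$E=-\sum p_i\log p_i$ is at most $\log|H:K|$, and
\[
\Ent\mu=E+\sum p_i\Ent\mu_i,\qquad
\Ent(\mu*u_{K'})=E+\sum p_i\Ent(\mu_i*u_{K'}).
\]
Consequently
\begin{align*}
\sum p_i\Delta_1(K,\mu_i)&=\log|K|+E-\Ent\mu\leq\Delta_1(H,\mu),\\
\sum p_i\Delta_2(K,\mu_i)&=\Ent(\mu*u_{K'})-\Ent\mu\leq\Delta_2(H,\mu)-\tfrac1{128}.
\end{align*}
So for some $i$ we can replace $(H,\mu)$ by $(K,\mu_i)$ and lower
$\Delta_1+\Delta_2$ by at least $\frac1{128}$. The new measure is again
supported in a left translate of $S$.

This process stops after at most $256\Lambda$ steps. The final pair $(H,\mu)$
satisfies the bound on the index and $\Delta_1\leq2\Lambda$, and all the
representations in (ii) are linear.

Call a set of linear characters \emph{dissociated} if no product of them with
exponents in $\{-1,0,1\}$, not all zero, is trivial. Among the linear
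characters with $|\chi(\mu)|\geq\frac12$ choose a maximal dissociated set
$\chi_1,\dots,\chi_r$. Maximality gives (ii).

To bound $r$, choose $\omega_i$ of modulus $1$ with
$\omega_i\chi_i(\mu)=|\chi_i(\mu)|$, and put
\[
R=\prod_{i=1}^r\bigl(1+\tfrac14\operatorname{Re}(\omega_i\chi_i)\bigr).
\]
This function is positive, and by dissociativity its average over $H$ is $1$.
We have $\log(1+t)\geq t-t^2$ for $|t|\leq\frac14$, so
\[
0\leq D(\mu\,\|\,Ru_H)=\Delta_1-\sum_h\mu(h)\log R(h)
\leq2\Lambda-r\bigl(\tfrac18-\tfrac1{16}\bigr).
\]
Thus $r\leq32\Lambda$.
\end{proof}

For the rest of this section let $X,Y\subseteq G$ have density at least
$\alpha$, let $f:G\to[0,1]$ be any function, and put
\[
\Phi(g)=\E_{x\in X,\,y\in Y}\,f(x^{-1}gy).
\]
The next lemma is a form of the main result of Croot and Sisask \cite{CS}.

\begin{lem}
\label{lem:1.3}
Let $0<\delta<1$ and $t=\lceil\delta^{-2}\log(4/\alpha\delta)\rceil$. There is
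a set $S\subseteq G$ of density at least $\alpha^t/2$ such that
$|\Phi(sg)-\Phi(g)|\leq4\delta$ for all $s\in S^{-1}S$ and $g\in G$.
\end{lem}

\begin{proof}
For $\mathbf x=(x_1,\dots,x_t)\in G^t$ put
\[
\varphi_{\mathbf x}(g)=\frac1t\sum_if(x_i^{-1}g),\qquad
\Phi_{\mathbf x}(g)=\E_{y\in Y}\varphi_{\mathbf x}(gy),
\]
and let $\varphi(g)=\E_{x\in X}f(x^{-1}g)$. Call $\mathbf x$ \emph{good} if
the set of $g$ with $|\varphi_{\mathbf x}(g)-\varphi(g)|>\delta$ has density
at most $\alpha\delta$. This set then contains at most a proportion $\delta$
of any translate $gY$, so $|\Phi_{\mathbf x}-\Phi|\leq2\delta$ everywhere.

For fixed $g$ and random $\mathbf x\in X^t$, Hoeffding's inequality bounds the
probability of $|\varphi_{\mathbf x}(g)-\varphi(g)|>\delta$ by
$2e^{-2t\delta^2}\leq\alpha\delta/2$. By Markov's inequality at least half of
$X^t$ is good. Averaging over $\mathbf z\in G^t$, we find a $\mathbf z$ for
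which
\[
S=\{s\in G:\ (s^{-1}z_1,\dots,s^{-1}z_t)\text{ is good}\}
\]
has density at least $\alpha^t/2$. For $s\in S$ we have
$|\Phi_{\mathbf z}(sg)-\Phi(g)|\leq2\delta$ for all $g$. Hence if
$s_1,s_2\in S$, both $\Phi(s_1^{-1}s_2g)$ and $\Phi(g)$ are within $2\delta$
of $\Phi_{\mathbf z}(s_2g)$.
\end{proof}

We also need Gowers' argument, applied inside a subgroup. Write $d_\rho$ for
the degree of $\rho$, and $\|\cdot\|_{\rm tr}$, $\|\cdot\|_{\rm HS}$ for the
trace and Hilbert--Schmidt norms. Norms of functions are taken with respect to
the uniform probability measure, and $m_X=\frac{|G|}{|X|}1_X$.

\begin{lem}
\label{lem:1.4}
Let $H\leq G$ and $g\in G$. There are matrices $M_\rho$, indexed by the
irreducible representations of $H$, such that
\[
\Phi(hg)=\sum_\rho\tr(\rho(h)M_\rho)\quad(h\in H),\qquad
\sum_\rho d_\rho^{1/2}\|M_\rho\|_{\rm tr}\leq\frac1\alpha .
\]
\end{lem}

\begin{proof}
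For $a,b\in G$ define functions on $H$ by $\xi_a(u)=m_X(ua)$,
$\zeta_b(u)=m_{gY}(ub)$ and $f_{a,b}(u)=f(a^{-1}ub)$. Then
\[
\Phi(hg)=\E_{a,b\in G}\,\E_{u,v\in H}\,\xi_a(u)\zeta_b(v)f_{a,b}(u^{-1}hv).
\]
For a function $\xi$ on $H$ let $\hat\xi(\rho)=\E_u\xi(u)\rho(u)^*$. Fourier
inversion for $f_{a,b}$ gives the first formula with
\[
M_\rho=d_\rho\,\E_{a,b}\,\hat\zeta_b(\rho)^*\hat f_{a,b}(\rho)\hat\xi_a(\rho).
\]
Parseval's identity reads $\sum d_\rho\|\hat\xi(\rho)\|_{\rm HS}^2=\|\xi\|_2^2$.
In particular $\|\hat f_{a,b}(\rho)\|\leq d_\rho^{-1/2}$. Using the
Cauchy--Schwarz inequality we obtain
\begin{align*}
\sum_\rho d_\rho^{1/2}\|M_\rho\|_{\rm tr}
&\leq\E_{a,b}\sum_\rho d_\rho\|\hat\zeta_b(\rho)\|_{\rm HS}\|\hat\xi_a(\rho)\|_{\rm HS}\\
&\leq\E_{a,b}\|\zeta_b\|_2\|\xi_a\|_2\leq\|m_{gY}\|_2\|m_X\|_2\leq\frac1\alpha .\qedhere
\end{align*}
\end{proof}

\begin{prop}
\label{prop:1.5}
Let $0<\varepsilon<1$. There is a Bohr set $\B$ of index $\exp(O(L^6))$, rank
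$O(L^4)$ and radius at least $\exp(-O(L))$ such that
\[
|\Phi(hg)-\Phi(g)|\leq\varepsilon\quad\text{for all } h\in\B,\ g\in G.
\]
The implied constants depend only on $\varepsilon$.
\end{prop}

\begin{proof}
Put
\[
k=\lceil\log(4/\alpha\varepsilon)\rceil,\qquad
\delta=\varepsilon/16k,\qquad d_0=(4/\alpha\varepsilon)^2 .
\]
Let $S$ be given by Lemma~\ref{lem:1.3}. Here $t=O(L^3)$, so $S$ has density
at least $e^{-\Lambda}$ with $\Lambda=O(L^4)$. Let $H$, $\mu$ and
$\chi_1,\dots,\chi_r$ be given by Proposition~\ref{prop:1.2}, and let $\B$ be
the corresponding Bohr set of radius $\theta=\alpha\varepsilon/(2r+2)$. As
$\log d_0=O(L)$, its index, rank and radius are as stated.

Let $\nu$ be the $k$-th convolution power of $\check\mu*\mu$. It is supported
in $(S^{-1}S)^k\cap H$. Fix $g\in G$, and for $h\in H$ put
\[
\Psi(h)=\sum_s\nu(s)\Phi(shg).
\]
By the choice of $S$ we have $|\Psi(h)-\Phi(hg)|\leq4k\delta=\varepsilon/4$.
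It is therefore enough to show that $|\Psi(h)-\Psi(1)|\leq\varepsilon/2$ for
$h\in\B$. By Lemma~\ref{lem:1.4}
\begin{align*}
|\Psi(h)-\Psi(1)|
&=\Bigl|\sum_\rho\tr\bigl(\rho(\nu)(\rho(h)-1)M_\rho\bigr)\Bigr|\\
&\leq\frac1\alpha\max_\rho\ d_\rho^{-1/2}\,\|\rho(\mu)\|^{2k}\,\|\rho(h)-1\| .
\end{align*}
We check that each term in the maximum is at most $\alpha\varepsilon/2$. If
$d_\rho>d_0$, it is at most $2d_0^{-1/2}$. If $\|\rho(\mu)\|<\frac12$, it is
at most $2\cdot4^{-k}$. Otherwise $\rho=\prod\chi_i^{e_i}$ with $|e_i|\leq1$,
and it is at most $r\theta$. All three bounds are at most
$\alpha\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Apply Proposition~\ref{prop:1.5} with $X=Y=A$, $f=1_{A^{-1}A}$ and
$\varepsilon=\frac12$. As $\Phi(1)=1$, we have $\Phi(h)>0$ for every $h\in\B$.
So $a^{-1}hb\in A^{-1}A$ for some $a,b\in A$, and $h\in AA^{-1}AA^{-1}$.
\end{proof}

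Taking instead $X=A^{-1}$, $Y=B$ and $f=1_{AB}$, and averaging over $h\in\B$,
we get a statement about two sets.

\begin{cor}
If $A,B\subseteq G$ have density at least $\alpha$, then $AB$ contains $99\%$
of a translate $a\B b$ of a Bohr set of complexity at most $cL^6$.
\hfill $\square$
\end{cor}

\section{Products of three sets}
\label{sec:2}

\setcounter{thm}{0}

Theorem~\ref{thm:2} follows from the case $T=\B$ of the next proposition.
Implied constants in this section depend only on $\varepsilon$.

\begin{prop}
\label{prop:2.1}
Let $0<\varepsilon<1$ and let $A,B,C\subseteq G$ have density at least
$\alpha$. Suppose that for some $g\in G$ the number of triples in
$A\times B\times C$ with product $g$ is not within a factor $1\pm\varepsilon$
of $|A||B||C|/|G|$.

Then there is a Bohr set $\B$ of index $\exp(O(L^{12}))$, rank $O(L^8)$ and
radius at least $\exp(-O(L^2))$ with the following property. For every
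non-empty $T=T^{-1}\subseteq\B$, one of the sets $A$, $B$ has density in some
translate $xTy$ at least $1+\varepsilon/25$ times its density in $G$.
\end{prop}

\begin{proof}
For $U\subseteq G$ put $f_U=m_U-1$. Define functions $\sigma$ and $\phi_U$ on
$G$ by
\[
\sigma(xy^{-1})=\E_zf_A(xz^{-1})f_{B^{-1}}(yz^{-1}),\qquad
\phi_U(xy^{-1})=\E_zf_U(xz^{-1})f_U(yz^{-1}).
\]
The right hand sides do depend only on $xy^{-1}$. The number of pairs in
$A\times B$ with product $h$ is $(1+\sigma(h))|A||B|/|G|$, so our hypothesis
says that $|\E_{w\in C}\,\sigma(gw^{-1})|>\varepsilon$. Let $p$ be the least
positive even integer with $\alpha^{-1/p}\leq2$. Then $p=O(L)$, and H\"older's
inequality gives $\|\sigma\|_p\geq\varepsilon/2$.

Expanding the power we see that for every $j\geq0$
\begin{equation}
\label{eq:1}
\E\,\phi_U^{\,j}=\E_{z_1,\dots,z_j}\Bigl(\E_x\prod_{i=1}^jf_U(xz_i^{-1})\Bigr)^2\geq0 .
\end{equation}
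Expanding $\E\,\sigma^p$ in the same way and applying the Cauchy--Schwarz
inequality in $z_1,\dots,z_p$, we get
$\|\sigma\|_p^2\leq\|\phi_A\|_p\|\phi_{B^{-1}}\|_p$. Hence
$\|\phi_U\|_p\geq\varepsilon/2$ for $U=A$ or $U=B^{-1}$. As $T=T^{-1}$, it is
enough to prove the conclusion for $U$.

Put $\psi=1+\phi_U$. Then
\[
\psi(xy^{-1})=\E_zm_U(xz^{-1})m_U(yz^{-1})\geq0,\qquad
\psi(h)=\E_{u\in U}m_U(hu).
\]
Let $m=\lceil4/\varepsilon\rceil$. By \eqref{eq:1} and the binomial theorem
\[
\E\,\psi^{mp}\geq\binom{mp}{p}\E\,\phi_U^{\,p}\geq(m\varepsilon/2)^p\geq2^p .
\]
Define $\eta$ by $(1+\eta)^3=2^{1/m}$, so that $\varepsilon/25\leq\eta\leq1$.
Let $q$ be the least integer with $q\geq mp$ and $(1+\eta)^{-q}\leq\eta/8$.
Then $q=O(L)$ and $\|\psi\|_q\geq(1+\eta)^3$. Put
\[
P=\{h\in G:\ \psi(h)\geq(1+\eta)^2\}.
\]

Now choose $z_1,\dots,z_q\in G$ independently at random and let
$W=Uz_1\cap\dots\cap Uz_q$. If $\beta\geq\alpha$ is the density of $U$, then
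two given elements $x,y$ both lie in $W$ with probability
$(\beta^2\psi(xy^{-1}))^q$. Let $\tau$ be the density of $W$, and let $\kappa$
be the density in $G^2$ of the set of pairs $(x,y)\in W^2$ with
$xy^{-1}\notin P$. We have
\[
\E\,\tau^2\geq\beta^{2q}(1+\eta)^{3q},\qquad
\E\,\kappa\leq\beta^{2q}(1+\eta)^{2q}\leq\frac\eta8\,\E\,\tau^2 .
\]
So for some choice of the $z_i$ we have
$\tau^2-4\kappa/\eta\geq\alpha^{2q}/2$. For this choice $\tau\geq\alpha^q/2$,
and $xy^{-1}\in P$ for all but a proportion $\eta/4$ of the pairs in $W^2$.

Apply Proposition~\ref{prop:1.5} with $X=Y=W^{-1}$, $f=1_P$ and error
$\eta/4$. Since $\log(3/\tau)=O(L^2)$, it gives a Bohr set $\B$ with the
stated parameters, and for every $h\in\B$
\[
\E_{x,y\in W}1_P(xhy^{-1})\geq1-\eta/2 .
\]
It follows that
\[
\E_{x,y\in W}\,\E_{u\in U}\,m_U(xhy^{-1}u)=\E_{x,y\in W}\,\psi(xhy^{-1})
\geq(1+\eta)^2(1-\eta/2)\geq1+\eta .
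\]
Averaging over $h\in T$ we find $x,y,u$ such that the average of $m_U$ over
$xTy^{-1}u$ is at least $1+\eta$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3}]
We may assume $n\geq2$. A Bohr set of rank $r$ in a subgroup $H$ contains the
intersection of the kernels of its characters, which has index at most $n^r$
in $H$. So the first statement follows from Theorem~\ref{thm:1}.

For the second we construct a descending sequence of subgroups $K$, with
elements $x,y\in G$ such that $A_1=x^{-1}A\cap K$ and $B_1=By^{-1}\cap K$ have
density at least $\alpha$ in $K$. We begin with $K=G$ and $x=y=1$. By
averaging there is a $z$ for which $C_1=yCz^{-1}\cap K$ has density at least
$\alpha$ in $K$. If $A_1B_1C_1=K$, then $ABC$ contains $xKz$, which is a coset
of a conjugate of $K$, and we stop.

Otherwise apply Proposition~\ref{prop:2.1} in $K$, with $\varepsilon=\frac12$
and with $T$ the intersection of the kernels. Then $T$ is a subgroup of index
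at most $n^{cL^{12}}$ in $K$, and $A_1$ or $B_1$ has $1.02$ times its former
density, or more, in a two-sided translate of $T$.

If this set is $A_1$, write the translate as a left coset $x_1K_1$ of a
conjugate $K_1$ of $T$, and choose a right coset $K_1y_1\subseteq K$ in which
$B_1$ has at least its former density. If it is $B_1$, exchange the roles of
left and right. Now replace $K,x,y$ by $K_1,xx_1,y_1y$. Neither density has
decreased, and their product has grown by a factor of at least $1.02$. This
can happen at most $cL$ times.
\end{proof}

\section{Eigenvectors in linear groups}
\label{sec:3}

\setcounter{thm}{0}

We turn to Theorem~\ref{thm:4}. Implied constants in this section are
absolute. For the standard facts about components and the generalised Fitting
subgroup we refer to \cite{As}, and for those about Specht modules to
\cite{Ja}.

Alternating groups are much larger, compared with the degrees of their
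representations, than the other quasisimple groups. We treat the two cases
separately.

\begin{lem}
\label{lem:3.1}
Let $m\geq7$ and let $U$ be a non-trivial irreducible $\mathbb CA_m$-module of
dimension $d$. Then some subgroup of index $\exp(O(\log^2d))$ in $A_m$ fixes a
non-zero vector of $U$.
\end{lem}

\begin{proof}
There is a partition $\lambda$ of $m$ such that the Specht module $S^\lambda$
restricts either to $U$ or to the sum of $U$ and its conjugate under $S_m$.
Conjugate partitions give the same restriction, so we may assume that the
first row of $\lambda$ is at least as long as the first column. Put
$j=m-\lambda_1$.

The module $S^\lambda$ has a non-zero vector fixed by the Young subgroup of
shape $\lambda$. Hence an $S_m$-conjugate of $A_{m-j}$ fixes a non-zero vector
of $U$. Its index in $A_m$ is at most $m^j$. It is well known that
$m\leq d+1$, so it remains to show that $j=O(\log d)$.

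Divide the cells $(a,b)$ of $\lambda$ into antidiagonals according to the
value of $a+b$. Suppose that there are $h$ of these, of sizes
$n_1,\dots,n_h$. If we fill the antidiagonals one after another with
$1,\dots,m$, in any order within each, we obtain a standard tableau. Thus
\[
2d\geq\dim S^\lambda\geq\prod n_i!\geq2^{m-h}.
\]
Now $h=a+b-1$ for some cell $(a,b)$. If $a=1$ or $b=1$, then
$h\leq\lambda_1$ and $m-h\geq j$. Otherwise $2(a+b)\leq ab+4\leq m+4$, so
$m-h\geq m/2-1\geq(j-1)/2$. In both cases $j\leq2\log_2d+3$.
\end{proof}

CFSG enters through the following lemma.

\begin{lem}
\label{lem:3.2}
Let $Q$ be a quasisimple group with a faithful irreducible representation of
degree $d$. If $Q$ is not isomorphic to $A_m$ with $m\geq7$, then
$|\Aut Q|\leq\exp(O(\log^2d))$.
\end{lem}

\begin{proof}
The group $\Aut Q$ embeds in $\Aut S$, where $S=Q/Z(Q)$. As $S$ is generated
by two elements \cite{AG}, it is enough to show that $\log|S|=O(\log^2d)$.
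Since $d\geq2$, any finite set of groups may be ignored.

If $S$ is of Lie type, of rank $r$ over $\mathbb F_q$, then
$\log|S|=O(r^2\log q)$. By the bounds of Landazuri and Seitz \cite{LS} we have
$r\log q=O(\log d)$, and the claim follows.

There remains the double cover $Q$ of $A_m$. The inverse images of Klein
four-groups acting on disjoint sets of four points are commuting quaternion
groups, and their common centre acts as $\pm1$. So
$d\geq2^{\lfloor m/4\rfloor}$, and $\log m!=O(\log^2d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
Let $G\leq GL(V)$ be finite with $\dim V=d$. Passing to a submodule we may
assume that $V$ is irreducible, and also that $d\geq2$. Then $V$ is induced
from a primitive module of some dimension $d'$ for a subgroup of index $d/d'$.
For $c_0\geq2$ we have
\[
(d/d')\exp(c_0\log^2d')\leq\exp(c_0\log^2d),
\]
so it is enough to treat primitive groups. By Clifford's theorem every normal
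subgroup of $G$ is then homogeneous on $V$. In particular every abelian normal
subgroup lies in the cyclic group $Z$ of scalars in $G$.

First consider the Fitting subgroup $F$. If $F$ had class $s\geq3$, the term
$\gamma_{s-1}(F)$ of its lower central series would be abelian, hence scalar,
which is absurd. So $F'\leq Z(F)=Z$. It follows that each $x\in F\setminus Z$
is conjugate to $\zeta x$ for some scalar $\zeta\neq1$, and so has trace zero.
Representatives of the cosets of $Z$ in $F$ are therefore linearly independent
matrices, and $|F:Z|\leq d^2$.

The group $F/Z$ has at most $2\log_2d$ generators, so it has
$\exp(O(\log^2d))$ automorphisms. The automorphisms of $F$ which are trivial
on both $Z$ and $F/Z$ correspond to homomorphisms $F/Z\to Z$, and there are at
most $d^2$ of these. Hence
\begin{equation}
\label{eq:2}
|G:C_G(F)|\leq\exp(O(\log^2d)).
\end{equation}

Next let $Q_1,\dots,Q_s$ be the components of $G$ and let $E$ be their
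product. An irreducible $E$-submodule $W$ of $V$ is faithful, by homogeneity.
As $E$ is a central product, $W=W_1\otimes\dots\otimes W_s$, where $W_i$ is a
faithful irreducible $Q_i$-module, of dimension $d_i\geq2$ say. From
$\prod d_i\leq d$ we get
\begin{equation}
\label{eq:3}
s\leq\log_2d,\qquad\sum_i\log^2d_i\leq\log^2d .
\end{equation}

Let $I$ be the set of those $i$ for which $Q_i$ is an alternating group of
degree at least $7$, and let $N$ be the direct product of these components.
Let $G_0$ consist of the elements of $G$ which centralise $F$ and every $Q_i$
with $i\notin I$, and induce an inner automorphism on every $Q_i$ with
$i\in I$. For $i\in I$ the outer automorphism group of $Q_i$ has order $2$.
So by \eqref{eq:2}, \eqref{eq:3} and Lemma~\ref{lem:3.2}
\[
|G:G_0|\leq|G:C_G(F)|\cdot s!\cdot2^s\prod_{i\notin I}|\Aut Q_i|
\leq\exp(O(\log^2d)).
\]
Each element of $G_0$ differs by an element of $N$ from one which centralises
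$F^*(G)=FE$. But $C_G(F^*(G))=Z(F^*(G))$ is abelian and normal, so it lies in
$Z$. Thus $G_0\leq NZ$.

Finally, for $i\in I$ take a subgroup $K_i\leq Q_i$ fixing a non-zero vector
$w_i\in W_i$, as in Lemma~\ref{lem:3.1}. For $i\notin I$ take any non-zero
$w_i\in W_i$. Then $w_1\otimes\dots\otimes w_s$ is a common eigenvector for
$Z\prod_{i\in I}K_i$. (If $s=0$, any non-zero vector will do.) By
\eqref{eq:3} the index of this subgroup is at most
\[
|G:G_0|\prod_{i\in I}|Q_i:K_i|\leq\exp(O(\log^2d)).\qedhere
\]
\end{proof}

A soluble group has no components, so for soluble groups all our results are
independent of CFSG.

\section{Additional remarks}
\label{sec:4}

\setcounter{thm}{0}

The subgroup $H$ in Theorem~\ref{thm:1} cannot be required to be normal. If
$A$ is a point stabiliser in $A_n$ with $n\geq5$, then $\alpha=1/n$, but the
only normal subgroup $H$ with $H'\subseteq A$ is the trivial one.

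Nor can its index be polynomial in $1/\alpha$. The example is a wreath product
of a kind familiar from the study of approximate groups, cf.\ \cite{EMPS}.

\begin{prop}
\label{prop:4.1}
For every $n\geq2$ there are a finite group $G$ and a subset $A$ of density at
least $6^{-n}$ such that $H'\subseteq AA^{-1}AA^{-1}$ implies $|G:H|\geq n!$.
\end{prop}

\begin{proof}
Take a prime $p>\max(n!,30)$, and let $G=V\rtimes S_n$ with
$V=\mathbb F_p^{\,n}$. Let $A$ consist of the products $v\sigma$, where
$\sigma\in S_n$ and all coordinates of $v\in V$ lie in $[-p/10,p/10]$. Then
$A$ has density at least $6^{-n}$. The vectors in $V\cap AA^{-1}AA^{-1}$ have
all their coordinates in $[-2p/5,2p/5]$.

Suppose that $|G:H|<n!$. Then $|V:V\cap H|<p$, so $H$ contains $V$, and
$H\neq V$. Thus $H'$ contains the non-zero subspace $[V,H]$. This subspace
contains a vector with a coordinate equal to $(p-1)/2$, and such a vector is
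not in $AA^{-1}AA^{-1}$.
\end{proof}

Theorem~\ref{thm:1} can itself be read as a Jordan type theorem, in which
covering numbers take the place of dimension. It gives a quantitative form of
the principle, due to Turing \cite{Tu} and Gelander \cite{Ge}, that limits of
finite homogeneous spaces are close to being abelian.

\begin{cor}
Let a finite group $G$ act by isometries on a metric space. Suppose that the
orbit of a point $x$ is covered by $N$ sets of diameter at most $\varepsilon$.
Then $G$ has a subgroup $H$ of index at most $\exp(c\log^63N)$ such that the
orbit $H'x$ has diameter at most $2\varepsilon$.
\end{cor}

\begin{proof}
For one of the covering sets $U$, the set $A=\{g:\ g^{-1}x\in U\}$ has density
at least $1/N$. Each element of $AA^{-1}$ moves $x$ by at most $\varepsilon$.
Now apply Theorem~\ref{thm:1}.
\end{proof}

We expect that the localisation to Bohr sets used in \cite{KM,BS} would remove
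the dependence on the exponent in Corollary~\ref{cor:3}, with a translate of a
Bohr set in place of a coset. We have not carried this out. The following
seems to need a new idea.

\begin{question}
Is there always a subgroup $H$ of index at most $\exp(cL\log 2L)$ with
$H'\subseteq AA^{-1}AA^{-1}$?
\end{question}

\end{document}
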